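# Instance optimality of adaptive finite elements for pointwise error control

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove optimality of the classical adaptive finite element method driven by maximum-norm residual indicators. On any Lipschitz polygon, for every polynomial degree and marking parameter, the method reaches tolerance $\varepsilon$ with at most a constant times as many elements as the best mesh for that tolerance. Its pointwise error is then $O(\varepsilon\log(1/\varepsilon))$. With an additional mesh grading step, the same holds in every dimension and for every iterate. The proof also gives almost $L^\infty$-stability of the Ritz projection on nonconvex polyhedra, and energy-norm instance optimality of unmodified maximum marking in two dimensions.

## 1. Introduction

### 1.1 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain, not necessarily convex. Fix $k\ge1$ and $q\in[2,\infty]$ with $\beta:=2-d/q>0$. For $f\in L^q(\Omega)$, let $u\in H^1_0(\Omega)$ solve
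$$a(u,\varphi):=(\nabla u,\nabla\varphi)=(f,\varphi)\qquad\forall\varphi\in H^1_0(\Omega).$$
Functions on $\Omega$ are extended by zero. We write $\|\cdot\|_U$ for the $L^2(U)$ norm, and omit $U=\Omega$.

A *mesh* $\mathcal T$ is a conforming partition into closed simplices. Each has a size $h_T$ with $\operatorname{diam}T\le\gamma h_T$ and $|T|\ge h_T^d/\gamma$, for a fixed $\gamma$. Let $h_{\mathcal T}$ be the piecewise constant size function and $\underline h$ its minimum. Let $V_{\mathcal T}\subset H_0^1(\Omega)$ be the Lagrange space of degree $k$, let $\mathcal R_{\mathcal T}$ be the Ritz projection, and set $u_{\mathcal T}=\mathcal R_{\mathcal T}u$. For $v\in V_{\mathcal T}$ define
$$\eta_{\mathcal T}(v,T)=h_T^\beta\|f+\Delta v\|_{L^q(T)}+h_T\|[\![\partial_nv]\!]\|_{L^\infty(\partial T\cap\Omega)}.$$
Put $\eta_{\mathcal T}(v)=\max_T\eta_{\mathcal T}(v,T)$ and $\eta(\mathcal T)=\eta_{\mathcal T}(u_{\mathcal T})$. For $q=\infty$ this is the classical maximum-norm estimator.

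Let $\mathbb T$ be the family of conforming newest vertex bisection refinements of a mesh $\mathcal T_0$ satisfying the usual matching condition [24]. On $\mathbb T$ we take $h_T=2^{-\operatorname{gen}(T)/d}$, where $\operatorname{gen}(T)$ is the generation of $T$. We write $\mathcal T\preceq\mathcal T'$ if $\mathcal T'$ refines $\mathcal T$. The coarsest refinement of $\mathcal T$ in $\mathbb T$ containing no element of $\mathcal M\subset\mathcal T$ is $\operatorname{refine}(\mathcal T,\mathcal M)$.

**Standard algorithm.** Fix $\theta\in(0,1]$. For $\ell=0,1,\dots$:

1. Compute $u_\ell=u_{\mathcal T_\ell}$ and $\eta_\ell=\eta(\mathcal T_\ell)$. Stop if $\eta_\ell=0$.
2. Choose any nonempty $\mathcal M_\ell\subset\{T\in\mathcal T_\ell:\eta_{\mathcal T_\ell}(u_\ell,T)\ge\theta\eta_\ell\}$.
3. Set $\mathcal T_{\ell+1}=\operatorname{refine}(\mathcal T_\ell,\mathcal M_\ell)$.

Call a mesh *$\mu$-graded* if
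$$h_T\le2h_{T'}+\mu\operatorname{dist}(T,T')\qquad\text{for all its elements }T,T'.\tag{1}$$
Quasi-uniform meshes, with $h_T\equiv h$, are $\mu$-graded for every $\mu>0$.

The **graded algorithm** adds a loop to step 3: while some pair violates (1), apply $\operatorname{refine}(\cdot,\{T\})$. Section 5 shows that this loop terminates.

### 1.2 Previous results

*Pointwise adaptivity.* Maximum-norm estimators go back to Eriksson [13], Nochetto [21] and Dari–Durán–Padra [3]. They are efficient, and reliable up to a logarithm that is necessary for linear elements (Demlow–Kopteva [5]). To my knowledge, no optimality theorem was known for an adaptive method driven by them. The closest results outside the energy norm are:

- Demlow–Stevenson [7]: optimal $L^2$ rates on convex domains, with enforced mild grading.
- Gantumur [14]: optimal $W^{1,p}$ rates, $1<p<\infty$, under stability hypotheses verified for $p$ near $2$.

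*Energy norm.* Optimal rates for bulk marking are classical [1, 2, 23], and hold for every bulk parameter below one (Diening–Storn [11]). Diening–Kreuzer–Stevenson [8] proved instance optimality in two dimensions for a *modified* maximum strategy; see [16] for higher degrees. For the unmodified strategy, Y. Li [18] proved optimal rates when refinement creates interior nodes. With one bisection per marked element, his bound loses a power of a logarithm.

*Ritz projection.* On quasi-uniform meshes, $L^\infty$-stability up to a logarithm is known for polygons (Schatz [22]) and convex polyhedra (see Leykekhman–B. Li [17]). The gradient estimates in [6, 9] also assume convexity.

### 1.3 New results

Define the BMO norm and the data oscillation by
$$\|v\|_*=\sup_{\text{balls }B\subset\mathbb R^d}\ \inf_{c\in\mathbb R}|B|^{-1/2}\|v-c\|_B,\qquad \operatorname{osc}_T=h_T^\beta\min_{p\in\mathbb P_{k-1}}\|f-p\|_{L^q(T)},$$
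and put $\operatorname{osc}(\mathcal T)=\max_T\operatorname{osc}_T$. The best total error on a mesh $\mathcal S$ is
$$E(\mathcal S)=\min_{v\in V_{\mathcal S}}\|u-v\|_*+\operatorname{osc}(\mathcal S).$$
Since $\|v\|_*\le\|v\|_{L^\infty}$, the theorems remain true if $E$ is defined by best $L^\infty$ approximation.

Constants depend only on $\Omega,k,q,\gamma,\mathcal T_0$ and, in statements about the algorithms, on $\theta$ and $\mu$. They never depend on $f$. The threshold $\mu_1>0$ below depends only on $\Omega,k,q,\gamma$.

**Theorem 1.** *Run the standard algorithm with $d=2$, or the graded algorithm with $d\ge2$ and $0<\mu\le\mu_1$. For each $\varepsilon>0$ there is a first index $\ell$ with $\eta_\ell\le\varepsilon$. It satisfies*
$$\|u-u_\ell\|_*+\operatorname{osc}(\mathcal T_\ell)\lesssim\varepsilon,\qquad\|u-u_\ell\|_{L^\infty}\lesssim\varepsilon\log\bigl(2+\|f\|_{L^q}/\varepsilon\bigr).$$
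*There is a constant $\kappa\in(0,1)$ such that, for every $\mathcal S\in\mathbb T$ with $E(\mathcal S)\le\varepsilon$,*
$$h_{\mathcal T_\ell}\ge\kappa h_{\mathcal S}\ \text{ a.e.},\qquad\#\mathcal T_\ell\le\kappa^{-d}\,\#\mathcal S.\tag{2}$$

Thus the computed mesh is nowhere much finer than any competing mesh. In particular, if the best total error with $N$ elements is $O(N^{-s})$, the outputs have pointwise error $O(N^{-s}\log N)$.

**Theorem 2.** *For the graded algorithm with $0<\mu\le\mu_1$, every $\ell$ and $\mathcal S\in\mathbb T$ with $\#\mathcal T_\ell>\kappa^{-d}\#\mathcal S$ satisfy*
$$\eta_\ell\lesssim E(\mathcal S),\qquad\|u-u_\ell\|_{L^\infty}\lesssim E(\mathcal S)\log\bigl(2+\|f\|_{L^q}/E(\mathcal S)\bigr).$$

**Theorem 3.** *On every $\mu_1$-graded mesh, not necessarily obtained by bisection, all $w\in H_0^1(\Omega)\cap L^\infty(\Omega)$ satisfy*
$$\|\mathcal R_{\mathcal T}w\|_*\lesssim\|w\|_{L^\infty},\qquad\|\mathcal R_{\mathcal T}w\|_{L^\infty}\lesssim\log(2+1/\underline h)\,\|w\|_{L^\infty}.$$

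**Theorem 4.** *Let $d=q=2$ and $Q(\mathcal T)=\|\nabla(u-u_{\mathcal T})\|^2+\sum_T\operatorname{osc}_T^2$. There is a constant $C$ such that the standard algorithm satisfies*
$$Q(\mathcal T_\ell)\le C\,Q(\mathcal S)\qquad\text{whenever }\mathcal S\in\mathbb T\text{ and }\#\mathcal T_\ell\ge C\,\#\mathcal S.$$

For $d=q=2$ our indicators are elementwise equivalent to the usual energy indicators. Since step 2 allows any $\theta$ and any nonempty subset, Theorem 4 covers the classical maximum strategy. It removes the modification in [8, 16] and, in two dimensions, the logarithm in [18].

*Scope.* We count elements, not arithmetic operations. Without grading, the pointwise result is proved only for $d=2$ and for the iterates selected by the tolerance test.

### 1.4 The idea

Z. Li, Liang and Xu [19, §§3.2, 4.2] study pointwise estimators for eigenvalue clusters. They test with *regularized derivative Green's functions* to show that the indicators of a difference of two discrete functions are a small multiple of the pointwise error. This contribution can then be absorbed.

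We also test with such functions, and a similar absorption arises when we compare the adaptive solution with a best approximation on an unrelated mesh. The source of a derivative Green's function has mean zero, and this cancellation makes the estimator equivalent to the total BMO error with no logarithm (Section 3). A discrete Hölder estimate supplies the small factor (Section 4). Consequently, an element much finer than the competing mesh is never marked (Section 5). No theorem of [19] is needed.

## 2. Preliminaries

### Geometry

Let $\omega_T$ be the union of the elements touching $T$. These elements have size $\simeq h_T$. Consider the continuous piecewise linear function whose value at each vertex is the largest adjacent $h_T$. Its gradient is bounded, so it is Lipschitz on $\Omega$. Hence
$$h_T\lesssim h_{T'}+\operatorname{dist}(T,T')\tag{3}$$
on every mesh.

Write $B_r$ for the open ball of radius $r$ about a point $x$. By (3) and the exterior cone condition, there are constants $\Lambda\ge3$ and $c_0,c_1>0$ with these properties.

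- **(M1)** If $x\in T$, then $\omega_T\subset B_{\Lambda h_T}$. For $r\ge h_T$, every element meeting $B_{2r}$ lies in $B_{\Lambda r}$.
- **(M2)** If $x\in T$, the elements meeting $B_{c_0h_T}$ have size $\simeq h_T$, and their number is bounded.
- **(M3)** If $B_{2r}\not\subset\Omega$, then $|B_{3r}\setminus\Omega|\ge c_1|B_r|$.

We enlarge $\Lambda$ so that $c_1\Lambda^d\ge2$.

We use these standard facts about bisection [1, 2, 24].

- **(B1)** The meshes in $\mathbb T$ are uniformly shape regular. Bisection simplices with overlapping interiors are nested. The overlay of two meshes in $\mathbb T$ belongs to $\mathbb T$.
- **(B2)** Every new element $T'$ of $\operatorname{refine}(\mathcal T,\{T\})$ satisfies $h_{T'}\ge2^{-1/d}h_T$ and $\operatorname{dist}(T,T')\lesssim h_{T'}$. Refining a set amounts to successive calls of this form.
- **(B3)** For any sequence of refinements starting at $\mathcal T_0$, the number of added elements is at most a constant times the total number of marked elements.

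We denote Lagrange interpolation onto $V_{\mathcal T}$ by $\Pi$. The piecewise linear Scott–Zhang interpolant, which preserves zero boundary values, is $I$.

### Elliptic estimates

Set
$$O(v,r)=r^{-d/2}\inf_c\|v-c\|_{B_r},\qquad D(v,r)=r^{1-d/2}\|\nabla v\|_{B_r}.$$
Then $O(v,r)\lesssim\|v\|_*$, and $O(v,r)\lesssim D(v,r)$ by Poincaré's inequality.

The interior and boundary Hölder estimates [15, Ch. 8], with Caccioppoli's inequality, give $\alpha_0>0$ such that
$$D(\zeta,r)\lesssim(r/R)^{\alpha_0}D(\zeta,R),\qquad0<r\le R,\tag{4}$$
whenever $\zeta\in H_0^1(\Omega)$ is harmonic in $\Omega\cap B_R$. The centre is arbitrary.

If $w\in H_0^1(\Omega)$ satisfies $a(w,\varphi)=(b,\varphi)+(F,\nabla\varphi)$ for all $\varphi\in H_0^1(\Omega)$, local boundedness [15, Thm. 8.25] gives
$$\|w\|_{L^\infty(B_r)}\lesssim r^{-d/2}\|w\|_{B_{2r}}+r^\beta\|b\|_{L^q(B_{2r})}+r\|F\|_{L^\infty(B_{2r})}.\tag{5}$$

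Finally, for $v$ vanishing outside $\Omega$,
$$r^{-d/2}\|v\|_{B_r}\lesssim\log(2+1/r)\,\|v\|_*.\tag{6}$$
To see this, compare the means on $B_r,B_{2r},\dots$ until half the ball lies outside $\Omega$.

**Lemma 5.** *Let $v\in V_{\mathcal T}$. There are $b$ and $F$ such that, for all $\varphi\in H_0^1(\Omega)$ and $T\in\mathcal T$,*
$$a(u-v,\varphi)=(b,\varphi)+(F,\nabla\varphi),\qquad h_T^\beta\|b\|_{L^q(T)}+h_T\|F\|_{L^\infty(T)}\lesssim\eta_{\mathcal T}(v).\tag{7}$$
*Moreover,*
$$\operatorname{osc}(\mathcal T)\le\eta_{\mathcal T}(v)\lesssim\|u-v\|_*+\operatorname{osc}(\mathcal T).\tag{8}$$

*Proof.* On an interior face, let $J$ be the sum of the two outer normal derivatives of $v$. Set $J=0$ on boundary faces. Then
$$a(u-v,\varphi)=\sum_T\Bigl((f+\Delta v,\varphi)_T-\tfrac12\int_{\partial T}J\varphi\Bigr).$$
On each $T$, choose a Raviart–Thomas polynomial $F$ with $F\cdot n=-J/2$ and $\|F\|_{L^\infty(T)}\lesssim\|J\|_{L^\infty(\partial T)}$. Then (7) holds with $b=f+\Delta v+\operatorname{div}F$, defined elementwise.

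The first inequality in (8) holds because $\Delta v|_T\in\mathbb P_{k-1}$. The second is the usual bubble argument. Let $X$ denote its right side. For $\varphi\in C_c^\infty(\Omega)$ supported in $\omega_T$, the function $\Delta\varphi$ has mean zero, so
$$|a(u-v,\varphi)|=|(u-v,\Delta\varphi)|\lesssim h_T^{d/2}\|u-v\|_*\|\Delta\varphi\|.$$
Let $p$ attain the minimum in $\operatorname{osc}_T$. Test with $p+\Delta v$ times a scaled smooth bump inside $T$. This gives $h_T^{2-d/2}\|p+\Delta v\|_T\lesssim X$.

Next extend $J$ from a face constantly in the normal direction. Test with this polynomial times a scaled smooth bump, centred on the face and supported in the two adjacent elements. Using the preceding bound, we get $h_T^{(3-d)/2}\|J\|_{\partial T}\lesssim X$. Equivalence of norms on polynomials gives (8). ∎

## 3. Derivative Green's functions and the BMO error

Let $\Sigma$ be the union of the $(d-2)$-dimensional faces of a fixed triangulation of $\partial\Omega$. We begin with a weighted estimate of Kondrat'ev type.

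**Lemma 6.** *Consider either*

*(a) $U=\Omega$ and $\rho=\operatorname{dist}(\cdot,\Sigma)$, or*

*(b) $U=\Omega\cap B$ for a ball $B$, and $\rho=\operatorname{dist}(\cdot,\partial U)$.*

*There is $\nu\in(0,\frac12]$ such that every $\psi\in H_0^1(U)$ with $\Delta\psi\in L^2(U)$ satisfies*
$$\sum_{j=0}^2\|\rho^{j-1-\nu}\nabla^j\psi\|_U\lesssim\|\rho^{1-\nu}\Delta\psi\|_U.$$
*Both $\nu$ and the constant depend only on $\Omega$.*

*Proof.* Hardy's inequalities for $\Omega$ and for balls give $\|v/\rho\|_U\le C_H\|\nabla v\|_U$ on $H_0^1(U)$. In case (a), use $\rho\ge\operatorname{dist}(\cdot,\partial\Omega)$. In case (b), $\rho$ is the minimum of the distances to $\partial\Omega$ and $\partial B$.

For $t>0$ put $m=(\rho+t)^{-\nu}$, so that $|\nabla m|\le\nu m/\rho$. With all norms taken on $U$,
$$\begin{aligned}\|\nabla(m\psi)\|^2&=(-\Delta\psi,m^2\psi)+\|\psi\nabla m\|^2\\&\le C_H\|\rho m\Delta\psi\|\,\|\nabla(m\psi)\|+\nu^2C_H^2\|\nabla(m\psi)\|^2.\end{aligned}$$
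Choose $\nu\le1/(2C_H)$ and absorb the last term. Applying Hardy's inequality again and letting $t\to0$ bounds the terms $j=0,1$.

For a small fixed $c$ and any $x\in U$, the set $U\cap B_{c\rho(x)}(x)$ is a ball, or a ball cut by one hyperplane on which $\psi=0$. The local $H^2$ estimate bounds $\nabla^2\psi$ on the concentric ball of half the radius by $\Delta\psi$, $\rho^{-1}\nabla\psi$ and $\rho^{-2}\psi$. Multiply by $\rho(x)^{1-\nu}$, square, and sum over a Whitney cover. ∎

Call $\phi\in L^2(\mathbb R^d)$ an *atom* if it vanishes outside some ball $B_r$, has $\int_{B_r}\phi=0$, and satisfies $\|\phi\|_{B_r}\le r^{-d/2}$. The model is $r$ times a derivative of a regularized delta function. By duality on each ball,
$$\|v\|_*\simeq\sup_{\phi\text{ atom}}|(v,\phi)|.$$

**Lemma 7.** *If $\phi$ is an atom and $g\in H_0^1(\Omega)$ solves $-\Delta g=\phi$ in $\Omega$, then $\|\nabla^2g\|_{L^1(\Omega)}\lesssim1$.*

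*Proof.* We have $|(\phi,v)|\le O(v,r)\lesssim D(v,r)$ for $v\in H_0^1(\Omega)$. Hence $\|\nabla g\|\lesssim r^{1-d/2}$.

For $R\ge r$, let $G=\mathbf 1_{\Omega\setminus B_R}\nabla g$. Define $\zeta\in H_0^1(\Omega)$ by $a(\zeta,v)=(G,\nabla v)$ for all $v$. Then $\zeta$ is harmonic in $\Omega\cap B_R$ and $\|\nabla\zeta\|\le\|G\|$. By (4),
$$\|G\|^2=(\phi,\zeta)\lesssim D(\zeta,r)\lesssim(r/R)^{\alpha_0}R^{1-d/2}\|G\|.$$
Put $r_j=2^jr$, $A_0=B_{2r}$, and $A_j=B_{r_{j+1}}\setminus\overline{B_{r_{j-1}}}$ for $j\ge1$. We have shown that
$$\|\nabla g\|_{A_j}\lesssim2^{-j\alpha_0}r_j^{1-d/2}.$$
By Poincaré's inequality, the means of $g$ on $A_j$ and $A_{j+1}$ differ by at most $C2^{-j\alpha_0}r_j^{2-d}$. They vanish for large $j$. Summing from infinity gives
$$\|g\|_{A_j}\lesssim2^{-j\alpha_0}r_j^{2-d/2}.$$

Let $(\chi_j)$ be a partition of unity subordinate to $(A_j)$, with $|\nabla^i\chi_j|\lesssim r_j^{-i}$. The last two bounds give $\|\Delta(\chi_jg)\|_\Omega\lesssim2^{-j\alpha_0}r_j^{-d/2}$.

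With $\rho=\operatorname{dist}(\cdot,\Sigma)$, every ball $B$ of radius $R$ satisfies
$$\|\rho^{\nu-1}\|_B\,\sup_B\rho^{1-\nu}\lesssim R^{d/2}.$$
Indeed, if $\operatorname{dist}(B,\Sigma)\ge R$, then $\rho$ varies by at most a factor $3$ on $B$. Otherwise $\rho\le3R$ on $B$. In that case $\int_B\rho^{2\nu-2}\lesssim R^{d+2\nu-2}$, because $\Sigma$ lies in finitely many affine subspaces of codimension two.

Cauchy–Schwarz and Lemma 6(a) now give $\|\nabla^2(\chi_jg)\|_{L^1(\Omega)}\lesssim2^{-j\alpha_0}$. Sum over $j$. ∎

**Proposition 8.** *On every mesh,*
$$\eta(\mathcal T)\simeq\|u-u_{\mathcal T}\|_*+\operatorname{osc}(\mathcal T),\qquad\|u-u_{\mathcal T}\|_{L^\infty}\lesssim\log(2+1/\underline h)\,\eta(\mathcal T).\tag{9}$$
*For $v\in V_{\mathcal T}$ and $w\in H_0^1(\Omega)\cap L^\infty(\Omega)$,*
$$\|u-u_{\mathcal T}\|_*\lesssim\eta_{\mathcal T}(v)+\|h_{\mathcal T}\nabla(u_{\mathcal T}-v)\|_{L^\infty},\tag{10}$$
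$$\|\mathcal R_{\mathcal T}w\|_*\lesssim\|w\|_{L^\infty}+\|h_{\mathcal T}\nabla\mathcal R_{\mathcal T}w\|_{L^\infty}.\tag{11}$$

*Proof.* Take $\phi$ and $g$ as in Lemma 7, and let $q'$ be the conjugate exponent of $q$. Since $q>d/2$, we have $W^{2,1}\hookrightarrow L^{q'}$. The Scott–Zhang estimates, the trace inequality and Lemma 7 therefore give
$$\sum_T\Bigl(h_T^{-\beta}\|g-Ig\|_{L^{q'}(T)}+h_T^{-1}\|\nabla(g-Ig)\|_{L^1(T)}+\|[\![\partial_nIg]\!]\|_{L^1(\partial T\cap\Omega)}\Bigr)\lesssim1.$$
By Galerkin orthogonality,
$$\begin{aligned}(u-u_{\mathcal T},\phi)&=a(u-v,g-Ig)-a(u_{\mathcal T}-v,g-Ig),\\(\mathcal R_{\mathcal T}w,\phi)&=a(w,Ig)+a(\mathcal R_{\mathcal T}w,g-Ig).\end{aligned}$$
The first identity and (7) give (10). In the second, integrate $a(w,Ig)$ by parts elementwise to obtain (11).

The equivalence in (9) follows from (8) and (10) with $v=u_{\mathcal T}$. For the pointwise bound, apply (5) at $x\in T$ with $r=c_0h_T/2$, and use (M2), (6) and (7). ∎

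## 4. A discrete Hölder estimate

Fix $x\in T\in\mathcal T$. Let $V(r)$ consist of the functions in $V_{\mathcal T}$ supported in $\overline{B_r}$, and set
$$P(z,r)=r^{1-d/2}\sup\{|a(z,\varphi)|:\varphi\in V(r),\ \|\nabla\varphi\|\le1\}.$$

**Proposition 9.** *There are $\mu_0>0$ and $0<\alpha\le\min\{1,\beta\}$ with the following property. Suppose that $d=2$ or that $\mathcal T$ is $\mu_0$-graded. Let $R\ge\Lambda^2h_T$, and let $z\in V_{\mathcal T}$ satisfy*
$$P(z,r)\le\Gamma\,(r/R)^\alpha\qquad\text{for }h_T\le r\le R.$$
*Then*
$$h_T\|\nabla z\|_{L^\infty(\omega_T)}\lesssim(h_T/R)^\alpha\bigl(\Gamma+O(z,R)\bigr).$$

The proof combines superapproximation as in Demlow–Guzmán–Schatz [4], Widman's hole-filling, and Campanato iteration, used for finite elements in [9, 12]. Unlike the De Giorgi theory in [10], it needs no angle condition.

*Proof.* **Step 1: a Caccioppoli inequality.** We show that every $z\in V_{\mathcal T}$ satisfies
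$$D(z,r)\lesssim O(z,\Lambda r)+P(z,\Lambda r)\qquad\text{for }r\ge h_T.\tag{12}$$
Let $c$ be the mean of $z$ on $B_{\Lambda r}$ if $B_{2r}\subset\Omega$, and let $c=0$ otherwise. Put $y=z-c$. In both cases, using (M3) in the second,
$$Y:=r^{-1}\|y\|_{B_{\Lambda r}}\lesssim r^{d/2-1}O(z,\Lambda r).$$
Choose $\chi\in C_c^\infty(B_{2r})$ with $0\le\chi\le1$, $\chi=1$ on $B_r$, and $|\nabla\chi|\lesssim1/r$. Set $X=\|\chi\nabla z\|$ and $\varphi=\Pi(\chi^2y)$. By (M1), $\varphi\in V(\Lambda r)$.

Let $K$ be an element meeting $B_{2r}$, so that $h_K\lesssim r$. Put $\chi_K=\min_K\chi$. On $K$, the operator $\Pi$ reproduces $\chi_K^2y$, and
$$|\chi^2-\chi_K^2|+h_K|\nabla\chi^2|\lesssim(h_K/r)(\chi_K+h_K/r).$$
Inverse estimates therefore give
$$\|\nabla(\chi^2y-\varphi)\|_K\lesssim r^{-1}(\chi_K+h_K/r)\|y\|_K.$$
Also $\chi_K\|\nabla z\|_K\le\|\chi\nabla z\|_K$ and $h_K\|\nabla z\|_K\lesssim\|y\|_K$. Summing over $K$ yields
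$$|a(z,\chi^2y-\varphi)|\lesssim Y(X+Y),\qquad\|\nabla\varphi\|\lesssim X+Y.$$
Thus
$$X^2=a(z,\chi^2y)-2(\chi\nabla z,y\nabla\chi)\lesssim\bigl(Y+r^{d/2-1}P(z,\Lambda r)\bigr)(X+Y),$$
which proves (12).

**Step 2: decay for discrete harmonic functions.** We find $\tau\in(0,1/\Lambda]$ and $M\ge\Lambda/\tau$ such that, for all $z\in V_{\mathcal T}$,
$$r\ge Mh_T,\quad P(z,r)=0\quad\Longrightarrow\quad D(z,\tau r)\le\tfrac12D(z,r).\tag{13}$$

*Case $d=2$.* Let $h_T\le s\le r/\Lambda^2$ and $A=B_{\Lambda^2s}\setminus B_s$. Let $c$ be the mean of $z$ on $A$ if $B_{2\Lambda s}\subset\Omega$, and zero otherwise. In the latter case, $|A\setminus\Omega|\ge|B_s|$ by (M3) and the choice of $\Lambda$. In both cases Poincaré's inequality gives $\|z-c\|_A\lesssim s\|\nabla z\|_A$.

Take a cutoff $\chi\in C_c^\infty(B_{2\Lambda s})$ equal to $1$ on $B_{\Lambda s}$, with $|\nabla\chi|\lesssim1/s$. Put $\varphi=\Pi(\chi(z-c))\in V(r)$. On elements meeting $B_s$ we have $\nabla\varphi=\nabla z$. Every other element $K$ on which $\varphi\not\equiv0$ lies in $A$. Freezing $\chi$ as in Step 1 gives
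$$\|\nabla\varphi\|_K\lesssim\|\nabla z\|_K+s^{-1}\|z-c\|_K.$$
Since $a(z,\varphi)=0$, it follows that $\|\nabla z\|_{B_s}^2\le C\|\nabla z\|_A^2$. Therefore
$$\|\nabla z\|_{B_s}^2\le\frac C{C+1}\|\nabla z\|_{B_{\Lambda^2s}}^2.$$
In two dimensions $D(z,s)=\|\nabla z\|_{B_s}$, so a fixed number of iterations proves (13).

*Case $d\ge3$.* By (1), elements meeting $B_r$ have size at most $\delta r$, where $\delta=2/M+\mu_0$. Let $U=\Omega\cap B_r$, and let $e$ be the $a$-orthogonal projection of $z$ onto $H_0^1(U)$. Then $\zeta=z-e$ is harmonic in $U$, and $D(\zeta,r)\le D(z,r)$.

Let $\psi\in H_0^1(U)$ solve $-\Delta\psi=e$, and put $\rho=\operatorname{dist}(\cdot,\partial U)\le r$. Choose $t=C\delta r$ larger than the diameter of every patch $\omega_K$ meeting $B_r$. Take a smooth cutoff $\xi$ on $U$ that vanishes for $\rho\le t$, equals $1$ for $\rho\ge3t$, and satisfies $|\nabla^j\xi|\lesssim t^{-j}$. Lemma 6(b) gives
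$$\|\nabla(\psi-\xi\psi)\|+t\|\nabla^2(\xi\psi)\|\lesssim t^\nu r^{1-\nu}\|e\|.$$
By the choice of $t$, the function $\varphi=I(\xi\psi)$ belongs to $V(r)$, and $\|\nabla(\psi-\varphi)\|\lesssim\delta^\nu r\|e\|$. Hence
$$\|e\|^2=a(z,\psi)=a(z,\psi-\varphi)\lesssim\delta^\nu r\|\nabla z\|_{B_r}\|e\|.$$
Now (12) and (4) give
$$D(z,\tau r)\lesssim D(\zeta,\Lambda\tau r)+(\tau r)^{-d/2}\|e\|\lesssim(\tau^{\alpha_0}+\tau^{-d/2}\delta^\nu)D(z,r).$$
Choose $\tau$ small, then $M$ large and $\mu_0$ small. This proves (13).

**Step 3: iteration.** For general $z$, let $z_1$ be its $a$-orthogonal projection onto $V(r)$. Then
$$D(z_1,r)=P(z,r),\qquad P(z-z_1,r)=0,\qquad D(z-z_1,r)\le D(z,r).$$
For $r\ge Mh_T$, (13) implies
$$D(z,\tau r)\le\tfrac12D(z,r)+\tau^{1-d/2}P(z,r).$$
Fix $\alpha\in(0,\min\{1,\beta\}]$ with $\tau^\alpha\ge3/4$. Put $r_j=\tau^jR/\Lambda$, and let $n$ be the first index with $r_n<Mh_T$. Iteration and (12) give
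$$D(z,r_n)\lesssim\tau^{n\alpha}\bigl(\Gamma+D(z,r_0)\bigr)\lesssim(h_T/R)^\alpha\bigl(\Gamma+O(z,R)\bigr).$$
Since $\Lambda h_T\le r_n<Mh_T$, (M1) and an inverse estimate finish the proof. ∎

## 5. Proof of Theorem 1

The next estimate is the central step. Neither mesh in it is assumed to refine the other.

**Proposition 10.** *Let $\mathcal T,\mathcal S\in\mathbb T$, and suppose that $d=2$ or that $\mathcal T$ is $\mu_0$-graded. If $T\in\mathcal T$ is contained in $S\in\mathcal S$, then*
$$\eta_{\mathcal T}(u_{\mathcal T},T)\le C_*\,(h_T/h_S)^\alpha\bigl(\eta(\mathcal T)+E(\mathcal S)\bigr).$$

*Proof.* Let $v\in V_{\mathcal S}$ attain the minimum in $E=E(\mathcal S)$. By (8), $\eta_{\mathcal S}(v)\lesssim E$. Fix $x\in T$ and put $R=ch_S$, with a small constant $c\le c_0$. If $h_T>R/\Lambda^2$, the claim is trivial for large $C_*$. So assume $h_T\le R/\Lambda^2$.

By (M2), elements of $\mathcal S$ meeting $B_R$ have size $\simeq h_S$. By (3), elements of $\mathcal T$ meeting $B_R$ have size $\lesssim R$. For small $c$, (B1) shows that each of the latter lies in an element of $\mathcal S$. Hence $\Pi v=v$ on $B_R$, where $\Pi$ interpolates onto $V_{\mathcal T}$.

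Put $z=u_{\mathcal T}-\Pi v$. For $r\le R$ and $\varphi\in V(r)$, Galerkin orthogonality gives $a(z,\varphi)=a(u-v,\varphi)$. Apply (7) on the mesh $\mathcal S$, together with Hölder's inequality, (M2) and $\|\varphi\|\lesssim r\|\nabla\varphi\|$. This yields
$$P(z,r)\lesssim r^\beta\|b\|_{L^q(B_R)}+r\|F\|_{L^\infty(B_R)}\lesssim(r/R)^\alpha E.$$
By (9),
$$O(z,R)\lesssim\|u-u_{\mathcal T}\|_*+\|u-v\|_*\lesssim\eta(\mathcal T)+E.$$
Proposition 9 now gives
$$h_T\|\nabla z\|_{L^\infty(\omega_T)}\lesssim(h_T/h_S)^\alpha\bigl(\eta(\mathcal T)+E\bigr).$$

The normal derivative of $v$ can jump on a face of $T$ only if that face lies in $\partial S$. Consequently
$$\eta_{\mathcal T}(\Pi v,T)\le(h_T/h_S)^\alpha\eta_{\mathcal S}(v,S)\lesssim(h_T/h_S)^\alpha E.$$
Finally, inverse estimates give
$$\eta_{\mathcal T}(u_{\mathcal T},T)\le\eta_{\mathcal T}(\Pi v,T)+Ch_T\|\nabla z\|_{L^\infty(\omega_T)}.$$
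The last three bounds prove the claim. ∎

We next construct a mesh that the algorithm cannot refine beyond. That mild grading costs only a constant factor was shown by Demlow and Stevenson [7]. We need a pointwise version.

**Lemma 11.** *There is $t_0\in(0,1)$ such that, for every $\mathcal S\in\mathbb T$ and $0<t\le t_0$, some $t$-graded $\mathcal S^+\in\mathbb T$ satisfies*
$$t\,h_{\mathcal S}\lesssim h_{\mathcal S^+}\le t\,h_{\mathcal S}\quad\text{a.e.}$$
*In particular, $\mathcal S\preceq\mathcal S^+$.*

*Proof.* The function $H(x)=\min_{S\in\mathcal S}(h_S+\operatorname{dist}(x,S))$ is $1$-Lipschitz. By (3), $h_{\mathcal S}\lesssim H\le h_{\mathcal S}$.

Starting from $\mathcal T_0$, refine one element $T$ with $h_T>t\min_TH$ for as long as there is one. By (B2), each new element $T'$ and each $y\in T'$ satisfy
$$tH(y)\le t\min_TH+Cth_{T'}\le(2^{1/d}+Ct)h_{T'}\le2h_{T'},$$
provided $t_0$ is small. The bound $tH\le2h_{T'}$ also holds on the initial elements, because $H\le1$.

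Sizes are thus bounded below, so the process stops. In the final mesh, $h_T\le tH\le2h_T$ on every $T$. Since $H$ is $1$-Lipschitz, this implies (1) with $\mu=t$. ∎

**The grading loop.** Suppose that $\mathcal T\preceq\mathcal S^+$, that $\mathcal S^+$ is $\mu$-graded, and that $T,T'\in\mathcal T$ violate (1). Then $T\notin\mathcal S^+$. Otherwise $T$ and the element of $\mathcal S^+$ inside $T'$ nearest to $T$ would also violate (1).

Hence $\operatorname{refine}(\mathcal T,\{T\})\preceq\mathcal S^+$. The grading loop therefore never passes beyond any $\mu$-graded refinement of its input. Lemma 11 provides such a refinement, so the loop terminates. Note also that $\mathcal T_0$ is $\mu$-graded.

**Proof of Theorem 1.** The threshold $\mu_1\le\mu_0$ is fixed in Section 6. We first show that, for every $\mathcal S\in\mathbb T$ and every index $\ell$,
$$\eta_j\ge E(\mathcal S)\ \text{ for all }j<\ell\quad\Longrightarrow\quad(2).\tag{14}$$

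Choose $t\le t_0$ with $2C_*t^\alpha<\theta$. For the graded algorithm, also require $t\le\mu$. Let $\mathcal S^+$ be given by Lemma 11. We prove by induction that $\mathcal T_j\preceq\mathcal S^+$ for $j\le\ell$.

This holds for $j=0$. Suppose it holds for some $j<\ell$. If a marked element $T\in\mathcal M_j$ belonged to $\mathcal S^+$, it would lie in some $S\in\mathcal S$ with $h_T\le th_S$. Proposition 10 would then give
$$\theta\eta_j\le\eta_{\mathcal T_j}(u_j,T)\le2C_*t^\alpha\eta_j<\theta\eta_j,$$
a contradiction. Thus $\operatorname{refine}(\mathcal T_j,\mathcal M_j)\preceq\mathcal S^+$. The grading loop preserves this relation, which completes the induction.

It follows that $h_{\mathcal T_\ell}\ge h_{\mathcal S^+}\ge\kappa h_{\mathcal S}$ with $\kappa\simeq t$. Nested simplices satisfy $|T|/|S|=(h_T/h_S)^d$. Each $S\in\mathcal S$ therefore overlaps at most $\kappa^{-d}$ elements of $\mathcal T_\ell$. This proves (14).

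Meshes with $E(\mathcal S)\le\varepsilon$ exist, because $u\in C(\overline\Omega)$ and $\operatorname{osc}_T\le h_T^\beta\|f\|_{L^q}$. Each step adds an element, so (14) forces $\eta_\ell\le\varepsilon$ after finitely many steps. At the first such index, (14) gives (2), and (9) gives the BMO bound.

It remains to bound the logarithm. Suppose $\eta_j\ge\varepsilon$ for all $j<\ell$. Apply Proposition 10 with $\mathcal S=\mathcal T_0$, for which $E(\mathcal T_0)\lesssim\|f\|_{L^q}$. Every element marked before step $\ell$ then satisfies
$$\theta\lesssim h_T^\alpha\bigl(1+\|f\|_{L^q}/\varepsilon\bigr).$$
By (B2), refining $T$ creates no element smaller than $2^{-1/d}h_T$. The grading loop selects only elements with $h_T>2\underline h$, so it does not decrease $\underline h$. Hence, on $\mathcal T_\ell$,
$$\log(2+1/\underline h)\lesssim\log\bigl(2+\|f\|_{L^q}/\varepsilon\bigr).\tag{15}$$
The pointwise estimate follows from (9). ∎

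## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 3.** We prove at the same time that
$$\eta(\mathcal T)\lesssim E(\mathcal T)\qquad\text{on }\mu_1\text{-graded meshes}.\tag{16}$$
Consider two cases:

- (i) $w\in H_0^1(\Omega)\cap L^\infty(\Omega)$ and $X=\|w\|_{L^\infty}$.
- (ii) $w=u-v$, where $v\in V_{\mathcal T}$ attains the minimum in $X=E(\mathcal T)$.

Put $z=\mathcal R_{\mathcal T}w$ and $G=\|h_{\mathcal T}\nabla z\|_{L^\infty}$. In case (ii), $z=u_{\mathcal T}-v$. By (11) in case (i), and by (8) and (10) in case (ii),
$$\|z\|_*\lesssim X+G.\tag{17}$$

Let $L\ge\Lambda^2$ and $\mu_1=\min\{\mu_0,1/(2L)\}$. Fix $x\in T$ and put $R=Lh_T$. By (1), all elements $K$ meeting $B_R$ satisfy $h_T/4\le h_K\le3h_T$. Let $h_T\le r\le R$ and $\varphi\in V(r)$.

In case (i), elementwise integration by parts and inverse estimates give
$$|a(z,\varphi)|=|a(w,\varphi)|\lesssim Xh_T^{-1}\|\nabla\varphi\|_{L^1}\lesssim Xh_T^{-1}r^{d/2}\|\nabla\varphi\|.$$
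In case (ii), (7) and (8) give
$$|a(z,\varphi)|\lesssim Xr^{d/2}\bigl(h_T^{-2}\|\varphi\|+h_T^{-1}\|\nabla\varphi\|\bigr).$$
In both cases $P(z,r)\lesssim L^2X\le L^3X(r/R)^\alpha$.

Apply Proposition 9 and (17), and maximize over $T$. This gives
$$G\le CL^3X+CL^{-\alpha}(X+G),$$
with $C$ independent of $L$. Fix $L$ so that $CL^{-\alpha}\le\frac12$. Then $G\lesssim X$, and hence $\|z\|_*\lesssim X$.

In case (i), this is the first assertion of Theorem 3. The second follows from (6) and $\|z\|_{L^\infty(T)}\lesssim h_T^{-d/2}\|z\|_T$. In case (ii), $u-u_{\mathcal T}=w-z$, so (9) gives (16). ∎

**Proof of Theorem 2.** The quantity $E$ does not increase under refinement. By (16) and (9),
$$\eta_\ell\lesssim E(\mathcal T_\ell)\le E(\mathcal T_j)\lesssim\eta_j\qquad\text{for }j\le\ell.\tag{18}$$
If $\#\mathcal T_\ell>\kappa^{-d}\#\mathcal S$, then (14) gives $j<\ell$ with $\eta_j<E(\mathcal S)$. Hence $\eta_\ell\lesssim E(\mathcal S)$.

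If $\eta_\ell=0$, then $u_\ell=u$. Otherwise (18) allows us to use (15) with $\varepsilon\simeq\eta_\ell$. By (9),
$$\|u-u_\ell\|_{L^\infty}\lesssim\eta_\ell\log\bigl(2+\|f\|_{L^q}/\eta_\ell\bigr).$$
The function $t\mapsto t\log(2+\|f\|_{L^q}/t)$ is increasing, which finishes the proof. ∎

## 7. Proof of Theorem 4

Let $d=q=2$ and $\mathcal T\preceq\mathcal T'$. Bisection halves $h_T^2$. Together with Galerkin orthogonality, this gives
$$Q(\mathcal T)-Q(\mathcal T')\simeq\|\nabla(u_{\mathcal T'}-u_{\mathcal T})\|^2+\sum_{T\in\mathcal T\setminus\mathcal T'}\operatorname{osc}_T^2.\tag{19}$$
The localized upper bound [2, Lemma 3.6] states that
$$\|\nabla(u_{\mathcal T'}-u_{\mathcal T})\|^2\lesssim\sum_{T\in\mathcal T\setminus\mathcal T'}\eta_{\mathcal T}(u_{\mathcal T},T)^2.$$
Thus, as in [18],
$$0\le Q(\mathcal T)-Q(\mathcal T')\lesssim\#(\mathcal T\setminus\mathcal T')\,\eta(\mathcal T)^2.\tag{20}$$

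We also use the interior node argument of Morin–Nochetto–Siebert [20], only to construct a comparison mesh. Take an element of $\mathcal T$ with largest indicator. Apply three generations of bisection to it and its edge neighbours, and restore conformity. Call the result $\mathcal T^\sharp$. This marks boundedly many elements, and creates a vertex inside each of these triangles and each of their edges.

Repeat the bubble argument of Lemma 5 with the hat functions of these vertices in place of the smooth bumps. By (B2), their supports have size comparable to the chosen element. The polynomials multiplying them have degree at most $k-1$, so the test functions $\varphi$ lie in $V_{\mathcal T^\sharp}$. We may therefore use
$$|a(u-u_{\mathcal T},\varphi)|\le\|\nabla(u_{\mathcal T^\sharp}-u_{\mathcal T})\|\,\|\nabla\varphi\|.$$
Only oscillation terms on refined triangles occur. By (19),
$$\eta(\mathcal T)^2\lesssim Q(\mathcal T)-Q(\mathcal T^\sharp).\tag{21}$$

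Now fix $\mathcal S\in\mathbb T$ and put $N=\#\mathcal S$. Define $\mathcal S_0=\mathcal S$ and $\mathcal S_{i+1}=\mathcal S_i^\sharp$. Summing (21) and using (9), we find $i<N$ with
$$E(\mathcal S_i)^2\lesssim\eta(\mathcal S_i)^2\lesssim Q(\mathcal S)/N.$$
The mesh $\mathcal S$ can be reached from $\mathcal T_0$ by marking at most $N$ elements in total. Hence (B3) gives $\#\mathcal S_i\lesssim N$.

If $\#\mathcal T_\ell\ge CN$ with $C$ large, then (14), applied to $\mathcal S_i$, gives $j<\ell$ with
$$\eta_j^2<E(\mathcal S_i)^2\lesssim Q(\mathcal S)/N.$$
Let $\mathcal T'$ be the overlay of $\mathcal T_j$ and $\mathcal S$. Every element of $\mathcal T_j\setminus\mathcal T'$ contains an element of $\mathcal S$, so there are at most $N$ of them. By (20), and since $Q(\mathcal T')\le Q(\mathcal S)$,
$$Q(\mathcal T_\ell)\le Q(\mathcal T_j)\lesssim Q(\mathcal T')+N\eta_j^2\lesssim Q(\mathcal S).\qquad∎$$
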